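\documentclass[preprint,12pt]{elsarticle}

\biboptions{sort&compress}

\usepackage{amsmath,amsthm,amssymb}

\def\Cset{\mathbb{C}}
\def\Ex{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\bD{\overline{D}}
\def\one{\mathbf{1}}
\def\fsep{\mathrm{sep}(f)}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\begin{document}

\begin{frontmatter}
\title{Global convergence and nearly optimal iteration bounds for the relaxed Weierstrass root-finding method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Weierstrass (Durand--Kerner) method is known to fail on open sets of polynomials and initial vectors. We prove that one scalar relaxation parameter removes this failure. With an explicit real damping factor, the method converges for every complex polynomial from almost every initial vector. With an explicit randomized complex factor, started on a circle, it finds all zeros of any polynomial of degree $n$ with zeros in the unit disk to accuracy $\varepsilon$ in $O(n\log n\log(n/\varepsilon))$ iterations, with any fixed probability less than one. Multiple zeros are allowed, and the bound contains no condition number. For relaxation parameters of modulus at most one and this initial vector, the bound is optimal up to the factor $\log n$.
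\end{abstract}
\end{frontmatter}

\section{Introduction}
\label{sec:intro}

Throughout the paper, $f\in\Cset[z]$ is a monic polynomial of degree $n\ge2$. A vector $\xi\in\Cset^n$ is a \emph{root-vector} of $f$ if $f(z)=\prod_{i}(z-\xi_i)$. On the set $\cD$ of vectors in $\Cset^n$ with distinct components, the \emph{Weierstrass correction} $W=(W_1,\dots,W_n)$ is given by
\[
W_i(x)=\frac{f(x_i)}{\prod_{j\ne i}(x_i-x_j)} .
\]
We study the global behavior of the \emph{relaxed Weierstrass iteration}
\begin{equation}\label{eq:relaxed}
x^{k+1}=x^k-h_k\,W(x^k),\qquad k=0,1,2,\dots,
\end{equation}
where the $h_k$ are scalars. The choice $h_k=1$ gives the classical method of Weierstrass \cite{Wei91}, also associated with Durand \cite{Dur60}, Dochev \cite{Doc62} and Kerner \cite{Ker66}.

The local and semilocal theory of the classical method is well developed; see Proinov \cite{Pro16} and the references there. That theory needs an initial vector whose corrections are already small compared with the distances between its components. In practice the method is started far from the zeros, and it was long expected to converge from almost every initial vector (see Green, Korsak and Pease \cite{GKP76}). This is true for $n=2$ and for $f(z)=z^3$. However, Reinke, Schleicher and Stoll \cite{RSS23} found attracting cycles for an open set of polynomials in every degree $n\ge3$. Grabbel, Srkalovic and Schleicher \cite{GSS26} recently did the same for the Ehrlich--Aberth method in degrees $n\ge7$. It is therefore natural to ask whether the Weierstrass method can be made globally convergent by a choice of $h_k$ alone, and how many iterations are then needed.

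We answer both questions. First, we consider the real damping factor
\begin{equation}\label{eq:real-rule}
h_k=h(x^k),\qquad h(x)=\frac1{1+100\,nH(x)},\qquad
H(x)=\sum_{i\ne j}\frac{|W_j(x)|^2}{|x_i-x_j|^2}.
\end{equation}
We prove that the resulting iteration converges for \emph{every} polynomial from almost every initial vector, and that it remains quadratically convergent at simple zeros (Theorem~\ref{thm:real}).

Second, we give a rule in which $h_k$ is a computable step length multiplied by a random number within distance $1/4$ of $1$. Suppose that the zeros of $f$ lie in the closed unit disk, and start from equally spaced points on the circle $|z|=8n$. We prove that, with probability at least $1-\eta$, all zeros are found to accuracy $\varepsilon$ after at most
\[
C\,n\ln\frac n\eta\,\Big(\ln\frac n\varepsilon+\frac1\eta\ln\frac n\eta\Big)
\]
iterations, where $C$ is an absolute constant (Theorem~\ref{thm:main}). This is the main result of the paper. It holds for each polynomial, however its zeros cluster. For $f(z)=z^n$, no choice of parameters with $|h_k|\le1$ needs fewer than $(n-1)\ln(8n/\varepsilon)$ iterations from this initial vector.

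To our knowledge, no bound polynomial in $n$ and $\ln(1/\varepsilon)$, valid for all complex polynomials, has been published for an iteration of the form \eqref{eq:relaxed}. The closest earlier work is the following. Pasquini and Trigiante \cite{PT85} gave a different simultaneous method, which converges from almost every initial vector when the zeros are real and simple. Hirsch and Smale \cite{HS79} and Shub and Smale \cite{SS86} used step length control to obtain global convergence of Newton's method, and \eqref{eq:real-rule} is in their spirit. Sumi \cite{Sum21} proved almost sure convergence of a randomly relaxed Newton method in one variable. Homotopy methods, which go back to Weierstrass himself, follow a prescribed path by solving a chain of auxiliary equations. Batra \cite{Bat10} did this with simultaneous iterations, in a number of steps quadratic in a condition number. Kim and Sutherland \cite{KS94} and Kim, Martens and Sutherland \cite{KMS18} analyzed path lifting in terms of the critical values of $f$. Bounds for Newton's method based on the area available to the orbits are due to Schleicher \cite{Sch23} and Bilarev, Aspenberg and Schleicher \cite{BAS16}.

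From these works we borrow the use of critical values, of Koebe's theorems and of area estimates. The new difficulty is that \eqref{eq:relaxed} has no corrector step and does not stay near a prescribed path. The obstacles to be avoided are the critical values of the rational function $\prod_j(z-x_j^k)/f(z)$, and they move in response to the errors of the iteration. We show that they move in a controlled way, that each of them can approach the origin only during one short time interval, and that a random path with independent perturbations on many scales evades all of them.

The paper is organized as follows. Section~\ref{sec:prelim} fixes the notation and recalls two known results. Section~\ref{sec:step} contains a pointwise estimate for one relaxed step. In Section~\ref{sec:real} we prove global convergence under the rule \eqref{eq:real-rule}. In Section~\ref{sec:geometry} we bound the Weierstrass correction in terms of critical values. In Section~\ref{sec:random} we define the randomized rule and prove that it converges almost surely. In Section~\ref{sec:complexity} we prove the iteration bound, combine it with the semilocal theorem of \cite{Pro16}, and give the example showing that it is nearly optimal.

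\section{Preliminaries}
\label{sec:prelim}

We write $D(a,r)$ and $\bD(a,r)$ for the open and the closed disk, and $\widehat{\Cset}$ for the Riemann sphere. Unless stated otherwise, $C$ denotes a positive absolute constant, which may change from line to line. For $x\in\cD$ we put
\[
g_x(z)=\prod_{j=1}^n(z-x_j),\qquad d_i(x)=\min_{j\ne i}|x_i-x_j|,\qquad
E(x)=\max_i\frac{|W_i(x)|}{d_i(x)},
\]
and we omit $x$ when it is clear from the context. Expansion into partial fractions gives
\begin{equation}\label{eq:lagrange}
\frac{f(z)}{g_x(z)}=1+\sum_{j=1}^n\frac{W_j}{z-x_j}.
\end{equation}

The first result we need is a special case of Proinov's semilocal theorem. It is obtained by taking $p=\infty$ in \cite[Theorem~8.8]{Pro16} (arXiv numbering), where the function $\phi$ of that theorem satisfies $\phi(1/(4n))\le\frac8{21}e^{1/4}<\frac12$.

\begin{proposition}[\cite{Pro16}]\label{prop:proinov}
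If $x^0\in\cD$ and $E(x^0)\le1/(4n)$, then the iteration \eqref{eq:relaxed} with $h_k=1$ is well-defined and converges to a root-vector $\xi$ of $f$. Moreover,
$|x_i^k-\xi_i|\le4\cdot2^{-2^k}|W_i(x^0)|$ for all $i$ and $k\ge0$.
\end{proposition}

\begin{proposition}[Koebe, see \cite{Dur83}]\label{prop:koebe}
Let $\varphi$ be univalent in $D(0,r)$. Then its image contains $D(\varphi(0),r|\varphi'(0)|/4)$, and
\[
|\varphi(v)-\varphi(0)|\le\frac{|\varphi'(0)|\,|v|}{(1-|v|/r)^{2}} .
\]
If $r=1$ and $\varphi$ omits the value $a$, then
\begin{equation}\label{eq:omit}
\left|\,\ln\left|\frac{\varphi(v)-a}{\varphi(0)-a}\right|\,\right|\le2\ln\frac{1+|v|}{1-|v|}.
\end{equation}
\end{proposition}

Inequality \eqref{eq:omit} follows by integrating $(1-|v|^2)|\varphi'(v)|\le4|\varphi(v)-a|$, which is the invariant form of the first statement.

\section{Some inequalities for a relaxed step}
\label{sec:step}

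Let $x\in\cD$ and $m=\lceil\log_4n\rceil$. Put
\[
\omega_i=\Big(\sum_{j\ne i}\frac{|W_j|^2}{|x_i-x_j|^2}\Big)^{1/2},\qquad
c_{il}=\sum_{j\ne i}\frac{W_j\,d_i^{\,l}}{(x_j-x_i)^{l+1}},\qquad
\omega=\max_i\omega_i .
\]
The step length of the randomized method will be determined by the function
\begin{equation}\label{eq:Omega}
\Omega(x)=\max_i\Big(\frac{4|W_i|}{d_i}+\omega_i+\sum_{l=0}^m4^{-l}|c_{il}|\Big).
\end{equation}
It can be evaluated in $O(n^2\log n)$ arithmetic operations and square roots. We also put $S_i(z)=\sum_{j\ne i}W_j/(z-x_j)$, so that
\begin{equation}\label{eq:taylor}
S_i(z)=-\sum_{l=0}^\infty c_{il}\Big(\frac{z-x_i}{d_i}\Big)^l\qquad\text{for }|z-x_i|<d_i .
\end{equation}

\begin{definition}
A number $A\ge0$ is \emph{admissible} for $x$ if
\[
|S_i(z)|\le2A\qquad\text{and}\qquad\sum_{j\ne i}\frac{|W_j|^2}{|z-x_j|^2}\le4A^2
\]
whenever $z\in\Cset$ and $x_i$ is a component of $x$ nearest to $z$.
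\end{definition}

\begin{lemma}\label{lem:admissible}
The numbers $\sqrt{nH(x)}$ and $\Omega(x)$ are admissible for $x$. Moreover, $|f/g_x-1|\le\Omega(x)$ outside the disks $D(x_j,d_j/4)$.
\end{lemma}

\begin{proof}
If $x_i$ is nearest to $z$, then $|z-x_j|\ge|x_i-x_j|/2$. Hence the second sum in the definition is at most $4\omega_i^2$. Since $\omega_i^2\le H$, the Cauchy--Schwarz inequality shows that $\sqrt{nH}$ is admissible.

We have $|c_{il}|\le\sqrt n\,\omega_i$, and so $\sum_{l>m}4^{-l}|c_{il}|\le\omega_i$. By \eqref{eq:taylor},
\[
|S_i(z)|\le\Omega-4|W_i|/d_i\qquad\text{on }\bD(x_i,d_i/4).
\]
By \eqref{eq:lagrange}, $|f/g_x-1|\le\Omega$ on the boundaries of these disjoint disks. By the maximum principle, the same bound holds outside them. If $z$ lies in one of the disks, then its center is the nearest component $x_i$, and $|S_i(z)|\le\Omega$. Otherwise $|S_i(z)|\le\Omega+4|W_i|/d_i\le2\Omega$.
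\end{proof}

\begin{lemma}\label{lem:step}
Let $A$ be admissible for $x$, let $g=g_x$, and define the polynomial $Q_h$ by
\[
\prod_{j=1}^n(z-x_j+hW_j)=g(z)+h\big(f(z)-g(z)\big)+Q_h(z).
\]
If $h\in\Cset$ and $|h|A\le1/20$, then at every point of $\Cset$,
\begin{equation}\label{eq:Q}
|Q_h|\le|h|^2\big(10A^2|g|+3A|f-g|\big).
\end{equation}
If $|h|A\le1/40$, then also $|\partial_hQ_h|\le4|h|\big(10A^2|g|+3A|f-g|\big)$.
\end{lemma}

\begin{proof}
By continuity we may assume that $g(z)\ne0$. Let $x_i$ be nearest to $z$, and put
\[
\alpha_j=\frac{W_j}{z-x_j},\qquad S=S_i(z),\qquad P=\prod_{j\ne i}(1+h\alpha_j),\qquad u=|h|A .
\]
The product in the lemma equals $g\,(1+h\alpha_i)P$, and $g\alpha_i=f-g-gS$ by \eqref{eq:lagrange}. Therefore,
\begin{equation}\label{eq:Q-identity}
Q_h=g\,(P-1-hS)-g\,hS\,(P-1)+h(f-g)(P-1).
\end{equation}
For $j\ne i$ we have $|h\alpha_j|\le2u\le1/10$. Thus $\ell=\sum_{j\ne i}\log(1+h\alpha_j)$ satisfies $|\ell-hS|\le\frac{20}9u^2$ and $|\ell|\le2.12\,u$. It follows that $|e^\ell-1-\ell|\le2.6\,u^2$. Hence $|P-1-hS|\le5u^2$ and $|P-1|\le2.25\,u$. Substituting these bounds and $|hS|\le2u$ into \eqref{eq:Q-identity}, we obtain \eqref{eq:Q}. The last statement is Cauchy's estimate on the disk with center $h$ and radius $|h|$.
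\end{proof}

\section{Global convergence with real damping}
\label{sec:real}

In this section we study the map $Tx=x-h(x)W(x)$, where $h$ is given by \eqref{eq:real-rule}. Put $\Lambda(x)=\sqrt{H(x)}$. Since $|W_i|\le\Lambda d_i$ and $h\Lambda\le1/20$, we have
\begin{equation}\label{eq:small-step}
|(Tx)_i-x_i|\le h\Lambda\,d_i\le d_i/20 .
\end{equation}
Thus $T$ is a real-analytic map of $\cD$ into itself, and every orbit is well-defined. We write
\[
\theta(x)=\sum_{k=0}^\infty h(T^kx).
\]

\begin{lemma}\label{lem:real-1}
Every orbit of $T$ is bounded. If $\theta(x)=\infty$, then $T^kx$ converges to a root-vector of $f$. If $\theta(x)<\infty$, then $\Lambda(T^kx)\to\infty$ and $\sum_k(h\Lambda)(T^kx)=\infty$.
\end{lemma}

\begin{proof}
Let $x^k=T^kx$, $g_k=g_{x^k}$ and $h_k=h(x^k)$. The admissible number $A=\sqrt{nH}$ satisfies $hA\le1/20$ and $hA^2\le1/100$. Lemma~\ref{lem:step} and the inequality $|g_k|\le|f|+|g_k-f|$ give
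\[
|g_{k+1}-f|\le\big(1-\tfrac34h_k\big)|g_k-f|+\tfrac1{10}h_k|f| .
\]
By induction, at every point of $\Cset$,
\begin{equation}\label{eq:real-invariant}
|g_k-f|\le|g_0-f|\prod_{j<k}\big(1-\tfrac34h_j\big)+\tfrac14|f| .
\end{equation}
Since $\deg(g_0-f)<n$, the polynomials $g_k$ have no zeros outside a fixed disk. Hence the orbit is bounded.

Suppose that $\theta(x)=\infty$, and take disks of a small radius $r$ about the distinct zeros of $f$. By \eqref{eq:real-invariant} and Rouch\'e's theorem, for all large $k$ each disk contains as many components of $x^k$ as zeros of $f$, counted with multiplicity. Suppose that $x_i^k$ lies in the disk about a zero whose distance from the other zeros is $\sigma$. Then $d_i(x^k)\le\sigma+2r$, so by \eqref{eq:small-step} this component cannot jump to another disk. Since $r$ is arbitrary, $x^k$ converges to a root-vector.

Suppose that $\theta(x)<\infty$. Then $h_k\to0$, and so $\Lambda(x^k)\to\infty$. The orbit is bounded, so $\min_id_i(x^k)\to0$. By \eqref{eq:small-step}, one step multiplies this minimum by at least $1-2h\Lambda\ge9/10$. Hence $\sum_k(h\Lambda)(x^k)$ diverges.
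\end{proof}

The next lemma shows that, near collisions of components, $T$ almost preserves the measure with density
\[
p(x)=\frac{|\Delta(x)|^2}{h(x)},\qquad\text{where}\quad\Delta(x)=\prod_{i<j}(x_i-x_j).
\]
We denote the real Jacobian determinant of $T$ by $J$.

\begin{lemma}\label{lem:real-2}
There are constants $\Lambda_0$ and $C_n$, depending only on $n$, such that $T$ is injective on $\mathcal U=\{x\in\cD:\Lambda(x)>\Lambda_0\}$ and
\begin{equation}\label{eq:jacobian}
p(Tx)\,J(x)\ge e^{-C_nh(x)}\,p(x)\qquad\text{for all }x\in\mathcal U .
\end{equation}
\end{lemma}

\begin{proof}
In this proof the constants depend on $n$. Fix $x$ with $\Lambda=\Lambda(x)\ge1$, and introduce coordinates $w$ by $y_j=x_j+d_j(x)w_j$. For $\|w\|_\infty\le1/4$, identity \eqref{eq:lagrange} gives
\begin{equation}\label{eq:Wy}
W_i(y)=\Big(W_i(x)+(y_i-x_i)\big(1+S_i(y_i)\big)\Big)\prod_{j\ne i}\frac{y_i-x_j}{y_i-y_j}.
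\end{equation}
Hence the holomorphic functions $W_i(y)/d_i(x)$ and $W_j(y)/(y_i-y_j)$ are $O(\Lambda)$ on this polydisk. By Cauchy's estimates, their first and second derivatives with respect to $w$ are $O(\Lambda)$ on $\|w\|_\infty\le1/8$. The corresponding derivatives of $H$ are therefore $O(\Lambda^2)$.

Consequently, there is $c=c(n)>0$ such that on $\|w\|_\infty\le c$ the value $H(y)$ is comparable to $\Lambda^2$, and the first and second derivatives of $\ln h$ are $O(1)$. On this polydisk $T$ has the form $w\mapsto w-V(w)$, where $V$ and $DV$ are $O(1/\Lambda)$. In particular, $T$ is injective there if $\Lambda_0$ is large.

Suppose that $x,x'\in\mathcal U$ and $Tx=Tx'$. By \eqref{eq:small-step}, both $d_i(x)$ and $d_i(x')$ are comparable to $d_i(Tx)$, and $|x_i-x_i'|=O(d_i(x)/\Lambda_0)$. For large $\Lambda_0$, the point $x'$ lies in the above polydisk about $x$. Hence $x'=x$.

Now put $U=\sum_{i<j}(W_i-W_j)/(x_i-x_j)$, and let $h'$ be the real directional derivative of $h$ at $x$ along $W(x)$. From \eqref{eq:Wy} we get $\partial W_i/\partial x_i=1+S_i(x_i)$, so that $\sum_i\partial W_i/\partial x_i=n-U$. The real trace of $DV(0)$ is thus $2h\re(n-U)+h'$. Taylor's formula and the bounds above give
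\begin{align*}
\ln J(x)&=-2hn+2h\re U-h'+O(\Lambda^{-2}),\\
\ln|\Delta(Tx)|^2-\ln|\Delta(x)|^2&=-2h\re U+O(\Lambda^{-2}),\\
\ln h(x)-\ln h(Tx)&=h'+O(\Lambda^{-2}).
\end{align*}
Adding these relations and using $\Lambda^{-2}=O(h)$, we obtain \eqref{eq:jacobian}.
\end{proof}

We can now prove the first of our two main results.

\begin{theorem}\label{thm:real}
Let $f\in\Cset[z]$ be any monic polynomial of degree $n\ge2$. The iteration \eqref{eq:relaxed} with the damping factor \eqref{eq:real-rule} is well-defined for every $x^0\in\cD$, and it converges to a root-vector of $f$ for Lebesgue almost every $x^0$. If the zeros of $f$ are simple, then the set of such $x^0$ is open and dense, and the convergence is quadratic.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:real-1}, the first claim follows if $\mathcal B=\{x:\theta(x)<\infty\}$ is a null set. We may assume that $\mathcal B$, and hence $\mathcal U$, is nonempty. For positive rational numbers $a$ and $b$, let $\mathcal A$ be the set of all $x$ such that
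\[
\theta(Tx)<a\le\theta(x)\quad\text{and}\quad T^kx\in\mathcal U,\ \ \|T^kx\|_\infty\le b\quad\text{for all }k\ge0 .
\]
On $\mathcal A$ we have $\theta\le a+1$. The sets $T^k\mathcal A$, $k\ge0$, are pairwise disjoint. Indeed, suppose that $T^kx=T^lx'$ with $x,x'\in\mathcal A$ and $k>l$. Injectivity gives $x'=T^{k-l}x$, and then $\theta(x')\le\theta(Tx)<a$, which is impossible.

By Lemma~\ref{lem:real-2} and a change of variables,
\begin{align*}
\int_{\mathcal A}\sum_{k\ge0}(h\Lambda)(T^kx)\,p(x)\,dx
&\le e^{C_n(a+1)}\sum_{k\ge0}\int_{T^k\mathcal A}h\Lambda p\,dx\\
&\le e^{C_n(a+1)}\int_{\|x\|_\infty\le b}\Lambda\,|\Delta|^2\,dx .
\end{align*}
The last integral is finite, because each $\Delta^2W_j/(x_i-x_j)$ is a polynomial in $x$. By Lemma~\ref{lem:real-1}, the integrand on the left is infinite everywhere on $\mathcal A$. Hence $\mathcal A$ is a null set.

If $x\in\mathcal B$, then a tail of its orbit lies in a bounded part of $\mathcal U$, and $\theta(T^kx)$ is strictly decreasing. So some iterate of $x$ belongs to one of the countably many sets $\mathcal A$. The function $J$ is real-analytic on the connected set $\cD$ and is nonzero on $\mathcal U$. It therefore vanishes only on a null set, and preimages of null sets under $T$ are null. Thus $\mathcal B$ is a null set.

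Finally, let $\xi$ be a root-vector with distinct components. Near $\xi$ we have $H(x)=O(\|x-\xi\|^2)$, and $x-W(x)-\xi=O(\|x-\xi\|^2)$ by \eqref{eq:Wy} applied at $\xi$. Hence $Tx-\xi=O(\|x-\xi\|^2)$. This gives quadratic convergence and shows that the basin of $\xi$ is open. The union of the basins has full measure, so it is dense.
\end{proof}

\begin{remark}
An exceptional set cannot be avoided. If the zeros are simple, then the basins of the $n!$ root-vectors are disjoint nonempty open sets, and they cannot cover the connected set $\cD$.
\end{remark}

\section{Critical values and the Weierstrass correction}
\label{sec:geometry}

In this section $x\in\cD$ is a vector none of whose components is a zero of $f$. Then
\[
F=g_x/f
\]
is a rational map of degree $n$ with $F(\infty)=1$, and the $x_j$ are its simple zeros. We put
\[
\delta=\delta(x)=\min\big(\{1/2\}\cup\{|v|:v\text{ is a critical value of }F\}\big)>0 .
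\]
The inverse of $F$ has $n$ univalent branches $\varphi_j\colon D(0,\delta)\to\Cset$. Their images $U_j$ are the components of $F^{-1}(D(0,\delta))$, and
\[
\varphi_j(0)=x_j,\qquad\varphi_j'(0)=1/F'(x_j)=W_j .
\]

\begin{lemma}\label{lem:koebe}
We have $\delta|W_j|\le4d_j$ for all $j$, and
\[
1+\Omega\le55/\delta+\omega\le(55+4\sqrt n)/\delta .
\]
The disks $B_j=D(x_j,\delta|W_j|/8)$ are pairwise disjoint, and $|F|<\delta/2$ on them.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:koebe}, $U_j$ contains $D(x_j,\delta|W_j|/4)$, and $\varphi_j(D(0,\delta/2))$ contains $B_j$. Since the $U_j$ are disjoint, this proves the first and the last claims. It also gives $\omega\le4\sqrt n/\delta$.

The same proposition shows that $\varphi_j(D(0,\delta/10))$ lies in the disk about $x_j$ of radius $\frac{10}{81}\delta|W_j|<d_j/2$. The circle $|z-x_i|=d_i/2$ meets none of the disks $D(x_j,d_j/2)$, so $|F|\ge\delta/10$ on it. By \eqref{eq:lagrange}, on this circle
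\[
|S_i|\le10/\delta+1+8/\delta\le19/\delta .
\]
Cauchy's estimates in \eqref{eq:taylor} give $|c_{il}|\le2^l\cdot19/\delta$. Therefore $\Omega\le16/\delta+\omega+38/\delta$.
\end{proof}

The factor $\sqrt n$ in Lemma~\ref{lem:koebe} is too large for a nearly linear iteration bound. The next two lemmas replace it by a quantity that will be small on average along an orbit.

\begin{lemma}\label{lem:scales}
Suppose that the set $\{z\in\widehat{\Cset}:|F(z)-1|\le2\}$ is connected and that $\delta\ge\rho>0$. Let $K=800n^2/\rho$. Then for all $i\ne j$ there is a zero $\xi$ of $f$ such that
\[
\frac1K\le\frac{|\xi-x_i|}{|x_j-x_i|}\le K .
\]
\end{lemma}

\begin{proof}
Put $r=|x_j-x_i|$ and $K_1=50/\delta$. Suppose that $|F|\le5$ on the annulus $r/K_1\le|z-x_i|\le K_1r$. Then the $k$th Laurent coefficient of $F$ with respect to $(z-x_i)/r$ has modulus at most $5K_1^{-|k|}$. Since $F(x_j)=0$, we get $|F|\le20/(K_1-1)<\delta$ on the circle $|z-x_i|=r$. This circle therefore lies in $U_j$. As $U_j$ is simply connected, it contains $x_i$, a contradiction.

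Hence the annulus contains a point $\zeta$ with $5<|F(\zeta)|\le\infty$. Let $G$ be the component of $\{|F-1|>2\}$ containing $\zeta$. It is a bounded domain that omits $x_i$, and it is simply connected by our hypothesis. Let $\psi\colon D(0,1)\to G$ be a conformal map with $\psi(0)=\zeta$.

The function $2/(F\circ\psi-1)$ is a proper self-map of the unit disk, that is, a Blaschke product, of degree at most $n$. Its modulus at $0$ is at most $1/2$. It therefore has a zero $v$ with $|v|\le2^{-1/n}\le1-1/(2n)$. The point $\xi=\psi(v)$ is a pole of $F$, and so a zero of $f$. By \eqref{eq:omit}, the ratio $|\xi-x_i|/|\zeta-x_i|$ lies between $1/(16n^2)$ and $16n^2$. Since $16n^2K_1\le K$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:area}
Let $0<\rho\le1/2$ and $K=800n^2/\rho$. There is an absolutely continuous measure $\mu$ on $\Cset$, depending only on $f$ and $\rho$, such that $\mu(\Cset)\le Cn\ln K$ and
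\begin{equation}\label{eq:area}
(1+\Omega(x))^2\le C\delta^{-2}\big(\ln K+\mu\{|F|<\delta/2\}\big)
\end{equation}
for every $x$ satisfying the hypotheses of Lemma~\ref{lem:scales}.
\end{lemma}

\begin{proof}
Take a Euclidean minimum spanning tree on the set of distinct zeros of $f$. For each edge, of length $\ell$ say, and each of its endpoints $q$, consider the measure with density $|z-q|^{-2}$ on the annulus
\[
\ell/(24nK)\le|z-q|\le24nK\ell .
\]
Let $\mu$ be the sum of these measures. There are at most $2n-2$ of them, so $\mu(\Cset)\le Cn\ln K$.

By Lemma~\ref{lem:koebe}, it suffices to bound each $\omega_i^2$ by the right side of \eqref{eq:area}. Fix $i$, let $\xi_0$ be a zero of $f$ nearest to $x_i$, and put $r_0=|x_i-\xi_0|$. For $j\ne i$ write $r=|x_j-x_i|$. Then $r\ge r_0/K$ by Lemma~\ref{lem:scales}. The radius of $B_j$ is at most $r/2$, and
\begin{equation}\label{eq:term}
\frac{|W_j|^2}{r^2}=\frac{64}{\pi\delta^2}\cdot\frac{\operatorname{area}B_j}{r^2}.
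\end{equation}

Consider first the indices $j$ with $r\le4Kr_0$. Their disks $B_j$ are disjoint and lie in the annulus $r_0/(2K)\le|z-x_i|\le6Kr_0$. The integral of $|z-x_i|^{-2}$ over this annulus is at most $C\ln K$. Hence these indices contribute at most $C\delta^{-2}\ln K$ to $\omega_i^2$.

Now let $r>4Kr_0$, and let $\xi$ be the zero given by Lemma~\ref{lem:scales}. Then $r/(2K)\le|\xi-\xi_0|\le2Kr$. By minimality of the tree, no edge on the path from $\xi_0$ to $\xi$ is longer than $|\xi-\xi_0|$. The path has fewer than $n$ edges, so it has a first edge of length $\ell\ge r/(8nK)$. The initial vertex $q$ of this edge satisfies $|q-\xi_0|\le r/8$. For $z\in B_j$ we obtain
\[
r/8\le|z-q|\le3r,\qquad 1/(16K)\le|z-q|/\ell\le24nK .
\]
Therefore $\mu(B_j)\ge\operatorname{area}(B_j)/(9r^2)$. By \eqref{eq:term} and Lemma~\ref{lem:koebe}, these indices contribute at most $C\delta^{-2}\mu\{|F|<\delta/2\}$.
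\end{proof}

\section{Global convergence with random relaxation}
\label{sec:random}

Let $\chi_{l,i}$, for $l\ge3$ and $i\ge0$, be independent random variables uniformly distributed in the unit disk. Put $r_l=2^{-l^2}$, and define a random path by
\begin{equation}\label{eq:gamma}
\gamma(t)=t+\int_0^t\sum_{l\ge3}2^{-l}\chi_{l,\lfloor s/r_l\rfloor}\,ds,\qquad t\ge0 .
\end{equation}
Note that $|\gamma'-1|\le1/4$ almost everywhere. The \emph{randomized Weierstrass method} is the iteration \eqref{eq:relaxed} with
\begin{equation}\label{eq:random-rule}
h_k=\gamma(t_{k+1})-\gamma(t_k),\qquad t_0=0,\qquad t_{k+1}=t_k+\frac{\kappa}{(1+\Omega(x^k))^2},
\end{equation}
where $\kappa=10^{-4}$. We interpolate the iterates by setting
\[
x(t)=x^k-\big(\gamma(t)-\gamma(t_k)\big)W(x^k)\qquad\text{for }t_k\le t\le t_{k+1}.
\]
Since $|W_i|\le\Omega d_i/4$, this curve stays in $\cD$. It is defined on $[0,t_\infty)$, where $t_\infty=\sup_kt_k$. The restriction of $\gamma$ to $[0,t]$ determines whether $t<t_\infty$ and, if so, determines $x(t)$.

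For the rest of the paper we assume that no component of $x^0$ is a zero of $f$. We write $g_t=g_{x(t)}$, $F_t=g_t/f$ and $\delta(t)=\delta(x(t))$. The first part of the next lemma shows that $\delta(t)$ is defined.

\begin{definition}
A \emph{track} is a locally Lipschitz function $v\colon[0,t_\infty)\to\Cset$ such that
\begin{equation}\label{eq:track}
|v'-\gamma'\,(1-v)|\le(|v|+\delta)/50\qquad\text{almost everywhere.}
\end{equation}
\end{definition}

\begin{lemma}\label{lem:tracks}
For every realization of $\gamma$ the following statements hold.
\begin{enumerate}[(i)]
\item The polynomials $g_t$ and $f$ have no common zero.
\item If $t_k\le t\le t_{k+1}$, then $2\delta(t)\ge1/(1+\Omega(x^k))$.
\item If $f(z)\ne0$, then $t\mapsto F_t(z)$ is a track.
\item The finite critical values of $F_t$, counted with multiplicity, can be labeled so that each of them is a track. There are at most $2n-2$ of them.
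\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_k\le t\le t_{k+1}$. Put $g=g_{t_k}$, $b=1/(1+\Omega(x^k))$ and $h=\gamma(t)-\gamma(t_k)$, so that $|h|\le\frac54\kappa b^2$. We apply Lemma~\ref{lem:step} with $A=\Omega(x^k)$. From $g_t=g+h(f-g)+Q_h$ we obtain
\begin{equation}\label{eq:gt-g}
|g_t-g|\le2\kappa\,(|g|+b|f|)
\end{equation}
and
\[
\partial_tg_t-\gamma'\,(f-g_t)=\gamma'\big(\partial_hQ_h+Q_h+h(f-g)\big).
\]
The modulus of the right side is at most
\[
\tfrac54|h|\big((50A^2+15A+1)|g|+(15A+1)|f|\big)\le80\kappa\,(|g|+b|f|).
\]
Combining this with \eqref{eq:gt-g}, we get
\begin{equation}\label{eq:ode}
|\partial_tg_t-\gamma'\,(f-g_t)|\le(|g_t|+b|f|)/100 .
\end{equation}

At a zero $\xi$ of $f$, this gives $|\partial_tg_t(\xi)|\le2|g_t(\xi)|$. Since $g_0(\xi)\ne0$, statement (i) follows.

On the circles $|z-x_j^k|=d_j(x^k)/4$ we have $b|f|\le|g|$ by Lemma~\ref{lem:admissible}. If $|v|<b/2$, then \eqref{eq:gt-g} gives $|g_t-vf-g|<|g|$ on them. By Rouch\'e's theorem, $v$ has $n$ distinct preimages under $F_t$, so it is not a critical value. This proves (ii). Statement (iii) follows from (ii) and \eqref{eq:ode}.

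The critical points of $F_t$ are the zeros in $\widehat{\Cset}$ of the Wronskian of $g_t$ and $f$, regarded as a form of degree $2n-2$. They can be labeled so as to depend continuously on the real parameter $t$. By (i), a zero of $f$ of multiplicity $q$ is a critical point of multiplicity exactly $q-1$ for all $t$. Hence the other labeled critical points never meet a zero of $f$, and their values are finite and continuous.

On $[t_k,t_{k+1}]$ the Wronskian depends polynomially on $h$, and the map $t\mapsto h$ is injective. So, apart from finitely many $t$, a labeled critical point is locally either equal to $\infty$ or a holomorphic function $c$ of $h$. In the first case its value is $1$, which satisfies \eqref{eq:track}. In the second case the derivative of $F_t(c)$ with respect to $t$ equals $(\partial_tF_t)(c)$, because $F_t'(c)=0$. Thus \eqref{eq:track} follows from \eqref{eq:ode} and (ii). The derivative is bounded on $[t_k,t_{k+1}]$, so the critical value is Lipschitz there.
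\end{proof}

\begin{lemma}\label{lem:track-properties}
Let $v$ be a track, and let $0\le s\le t<t_\infty$.
\begin{enumerate}[(i)]
\item The functions $\min\{1,|v|\}$ and $\delta$ are $3$-Lipschitz.
\item We have $|v(t)-1|\le\max\{1/4,\ e^{-(t-s)/2}|v(s)-1|\}$. In particular, all times at which $|v|\le1/2$ lie in one interval of length $3$.
\item If $|v(t)|\le r$, $\delta(t)\le r$ and $r+3(t-s)<1$, then
\[
\big|v(t)-v(s)-(\gamma(t)-\gamma(s))\big|\le2(t-s)\big(r+3(t-s)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:track}, $|v'|\le3$ whenever $|v|\le1$. Together with Lemma~\ref{lem:tracks}(iv), this gives (i). The function $u=|v-1|$ satisfies
\[
u'\le-\tfrac34u+\tfrac1{50}\big(u+\tfrac32\big)\le-\tfrac12u\qquad\text{whenever }u\ge\tfrac14 .
\]
This gives the inequality in (ii). The second claim in (ii) follows, because $|v|\le1/2$ implies $1/2\le u\le3/2$, and $2\ln3<3$. Finally, $|v'-\gamma'|\le2\max\{|v|,\delta\}$ by \eqref{eq:track}. Integrating this bound and using (i), we obtain (iii).
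\end{proof}

For $r>0$, let $Z_r$ be the union of the open disks of radius $r$ about the zeros of $f$.

\begin{lemma}\label{lem:convergence}
Suppose that $\inf_t\delta(t)>0$. Then $t_\infty=\infty$ and $x(t)$ converges to a root-vector $\xi$ of $f$. Moreover, $\|x(t)-\xi\|_\infty\le2nr$ whenever
\begin{equation}\label{eq:time}
e^{-t/2}\max_{\partial Z_r}|g_0-f|<r^n .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:koebe}, the sequence $\Omega(x^k)$ is bounded, so $t_\infty=\infty$. On $\partial Z_r$ we have $|f|\ge r^n$. If \eqref{eq:time} holds, then Lemmas~\ref{lem:tracks}(iii) and \ref{lem:track-properties}(ii) give $|F_t-1|<1$ on $\partial Z_r$. By Rouch\'e's theorem, each component of $Z_r$ then contains as many of the points $x_j(t)$ as zeros of $f$. The same is true at all later times, so by continuity no $x_j$ leaves its component. Each component has diameter at most $2nr$, and $r$ is arbitrary. This proves the lemma.
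\end{proof}

It remains to show that the tracks rarely come close to the origin. Let $\nu_t$ be the counting measure of the finite critical values of $F_t$, with multiplicity. For a fixed finite absolutely continuous measure $\mu$ on $\Cset$, let $\mu_t$ be the image of $\mu$ under $F_t$. By Lemma~\ref{lem:tracks}, both measures are transported by tracks. We set them equal to zero for $t\ge t_\infty$.

\begin{lemma}\label{lem:evasion}
Let $\lambda_t$ be either $\nu_t$ or $\mu_t$, and let $M$ be its total mass at $t=0$. Let $l_0\ge3$ be such that $\delta(0)\ge8r_{l_0}$. Then for all $0<\rho\le1/2$,
\begin{equation}\label{eq:evasion}
\Ex\int_0^{t_\infty}\one\{\delta(t)\le\rho\}\,\lambda_t\big(\bD(0,\rho)\big)\,dt\le C(l_0)\,M\rho^2,
\end{equation}
where $C(l_0)$ depends only on $l_0$.
\end{lemma}

\begin{proof}
Put $a_l=2^{-l}r_l$. By Lemma~\ref{lem:track-properties}(ii), the integral is at most $3M$, so we may assume that $\rho<a_{l_0}$. Then the integrand vanishes for $t<2r_{l_0}$, since $\delta$ is $3$-Lipschitz. Fix $t\ge2r_{l_0}$, and let $L$ be the largest index with $a_L>\rho$.

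\emph{Step 1: one random variable for each scale.} For $l_0\le l\le L$ put
\[
i_l=\lfloor t/r_l\rfloor-1,\qquad s_l=i_lr_l,\qquad\chi_l=\chi_{l,i_l},
\]
and put $s_{L+1}=t$. Then $t-2r_l<s_l\le t-r_l$. Since $r_{l+1}\le r_l/128$, the times $s_l$ increase with $l$. We condition on all random variables in \eqref{eq:gamma} other than $\chi_{l_0},\dots,\chi_L$.

The variable $\chi_l$ affects $\gamma'$ only on the interval $[s_l,s_l+r_l)\subset[0,t)$, and its total contribution to $\gamma$ is $a_l\chi_l$. Hence the state of the iteration at time $s_l$ does not depend on $\chi_l,\dots,\chi_L$. Neither does the point
\[
z_l=\gamma(s_l)-\gamma(t)+\sum_{j=l}^La_j\chi_j .
\]
For $l_0\le l\le L$ define
\[
\rho_l=\rho+\sum_{j=l}^L(a_j+28r_j^2),\qquad
Y_l=\one\{\delta(s_l)\le7r_l\}\,\lambda_{s_l}\big(\bD(z_l,\rho_l)\big).
\]
Let $z_{L+1}=0$ and $\rho_{L+1}=\rho$, and let $Y_{L+1}$ be the integrand in \eqref{eq:evasion} at time $t$. Each $Y_l$ is a function of the $\chi_j$ with $j<l$. Since $a_j\le r_j/8$, $28r_j^2\le r_j/16$ and $\rho<a_L$, we have
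\begin{equation}\label{eq:sizes}
\rho_l\le r_l/2\qquad\text{and}\qquad|z_l|\le3r_l\qquad(l_0\le l\le L).
\end{equation}

\emph{Step 2: passing from one scale to the next.} Let $l_0\le l\le L$, and consider a track $v$ that contributes to $Y_{l+1}$. By \eqref{eq:sizes} if $l<L$, and because $\rho<r_L$ if $l=L$, we have $|v(s_{l+1})|\le r_l$ and $\delta(s_{l+1})\le r_l$. Also,
\[
s_{l+1}-s_l\le2r_l\qquad\text{and}\qquad z_{l+1}-\big(\gamma(s_{l+1})-\gamma(s_l)\big)=z_l-a_l\chi_l .
\]
By Lemma~\ref{lem:track-properties}(i) and (iii), $\delta(s_l)\le7r_l$, and $v(s_l)$ lies within distance $R_l=\rho_{l+1}+28r_l^2$ of $z_l-a_l\chi_l$. Therefore,
\[
Y_{l+1}\le\one\{\delta(s_l)\le7r_l\}\,\lambda_{s_l}\big(\bD(z_l-a_l\chi_l,R_l)\big).
\]
As $\chi_l$ varies, the last disk stays inside $\bD(z_l,\rho_l)$, and it covers any given point with probability at most $(R_l/a_l)^2$. Averaging over $\chi_L,\dots,\chi_{l_0}$ in turn, and then removing the conditioning, we obtain
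\begin{equation}\label{eq:product}
\Ex\,Y_{L+1}\le\Big(\prod_{l=l_0}^L\frac{R_l}{a_l}\Big)^2\,\Ex\,Y_{l_0}.
\end{equation}

\emph{Step 3: the product telescopes.} For $l<L$ we have $R_l=a_{l+1}(1+\epsilon_l)$, where
\[
\epsilon_l=\frac1{a_{l+1}}\Big(\rho+\sum_{j=l+2}^La_j+28\sum_{j=l}^Lr_j^2\Big).
\]
Note that
\[
\frac{\rho}{a_{l+1}}\le\frac{a_L}{a_{l+1}},\qquad\frac{a_{l+2}}{a_{l+1}}=2^{-2l-4},\qquad\frac{r_l^2}{a_{l+1}}=2^{-l^2+3l+2}.
\]
Hence $\sum_l\epsilon_l\le C$. Moreover, $r_L^2\le4a_{L+1}\le4\rho$, so $R_L\le113\rho$. The product in \eqref{eq:product} is therefore at most $C\rho/a_{l_0}$. By \eqref{eq:sizes},
\[
\Ex\,Y_{L+1}\le C(l_0)\,\rho^2\,\Ex\,\lambda_{s_{l_0}}\big(\bD(0,1/2)\big).
\]
We now integrate over $t$. As a function of $t$, the time $s_{l_0}$ takes each value $ir_{l_0}$ on an interval of length $r_{l_0}$. By Lemma~\ref{lem:track-properties}(ii),
\[
r_{l_0}\sum_{i\ge0}\lambda_{ir_{l_0}}\big(\bD(0,1/2)\big)\le(3+r_{l_0})M .
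\]
This proves \eqref{eq:evasion}.
\end{proof}

\begin{theorem}\label{thm:almost-sure}
Let $f\in\Cset[z]$ be any monic polynomial of degree $n\ge2$, and let $x^0\in\cD$ be any vector none of whose components is a zero of $f$. Then the randomized Weierstrass method converges to a root-vector of $f$ with probability one. Moreover, with $l_0$ as in Lemma~\ref{lem:evasion},
\begin{equation}\label{eq:near-miss}
\Pr\big\{\inf_t\delta(t)<\rho\big\}\le24\,C(l_0)\,n\rho\qquad\text{for }0<\rho<\delta(0)/2 .
\end{equation}
\end{theorem}

\begin{proof}
Suppose that $\delta(t)<\rho$ for some $t<t_\infty$. Since $\delta$ is $3$-Lipschitz, we have $t>\rho/3$, and $\delta\le2\rho<1/2$ on $[t-\rho/3,t]$. At each time in this interval, some critical value lies in $\bD(0,2\rho)$. So the integral in \eqref{eq:evasion}, taken with $\lambda=\nu$ and with $2\rho$ in place of $\rho$, is at least $\rho/3$. Markov's inequality gives \eqref{eq:near-miss}. Letting $\rho\to0$, we see that $\inf_t\delta(t)>0$ almost surely. It remains to apply Lemma~\ref{lem:convergence}.
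\end{proof}

\section{Complexity of the relaxed Weierstrass method}
\label{sec:complexity}

In this section all zeros of $f$ lie in $\bD(0,1)$, which can always be arranged by scaling the variable. Following Aberth \cite{Abe73}, we place the initial approximations at equal distances on a circle:
\begin{equation}\label{eq:start}
x_j^0=R\,e^{2\pi\mathrm{i}j/n}\quad(j=1,\dots,n),\qquad R=8n .
\end{equation}

\begin{lemma}\label{lem:start}
For the initial vector \eqref{eq:start} we have $\delta(0)\ge1/4$. Moreover, the set $V_t=\{z\in\widehat{\Cset}:|F_t(z)-1|\le2\}$ is connected for every $t<t_\infty$.
\end{lemma}

\begin{proof}
Here $g_0(z)=z^n-R^n$. Suppose that $|F_0(z)|<1/4$. If $|z|\le R/2$, then $|g_0(z)|\ge\frac34R^n$ and $|f(z)|\le R^n$, which is impossible. Hence $|z|>4n$. Then $|f(z)|\le e^{1/4}|z|^n$, and so $|g_0(z)|\le|z|^n/3$. Since $|f'(z)|\le n|f(z)|/(|z|-1)$, we obtain
\[
|g_0(z)f'(z)|<n|z|^{n-1}|f(z)|=|g_0'(z)f(z)| .
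\]
Thus $z$ is not a critical point, and $\delta(0)\ge1/4$.

For $|z|\ge R$ we have $|f(z)/z^n-1|\le e^{1/8}-1\le1/7$, and hence $|F_0(z)-1|\le4/3$. So $V_0$ contains the connected set $\{|z|\ge R\}$, which contains every $x_j^0$. By Lemma~\ref{lem:track-properties}(ii), $V_s\subset V_t$ for $s\le t$. Since $x_j(s)\in V_s$, the curve $x_j(s)$, $0\le s\le t$, joins $x_j(t)$ to $\{|z|\ge R\}$ inside $V_t$.

Finally, each component of $V_t$ contains a component of $F_t^{-1}(D(1,2))$, which $F_t$ maps onto $D(1,2)$. Therefore each component of $V_t$ contains a zero $x_j(t)$ of $F_t$. It follows that $V_t$ is connected.
\end{proof}

We now come to the main result of the paper.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $f\in\Cset[z]$ be any monic polynomial of degree $n\ge2$ whose zeros lie in the closed unit disk, and let $0<\eta<1$. Apply the iteration \eqref{eq:relaxed}, \eqref{eq:random-rule} with the initial vector \eqref{eq:start}. Then the following statements hold.
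\begin{enumerate}[(i)]
\item \textsc{Convergence.} With probability one, $x^k$ converges to a root-vector $\xi$ of $f$.
\item \textsc{Number of iterations.} With probability at least $1-\eta$, for all $0<\varepsilon\le1$ simultaneously, we have $\|x^k-\xi\|_\infty\le\varepsilon$ whenever
\begin{equation}\label{eq:main}
k\ge C\,n\ln\frac n\eta\,\Big(\ln\frac n\varepsilon+\frac1\eta\ln\frac n\eta\Big).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (i) is contained in Theorem~\ref{thm:almost-sure}. By Lemma~\ref{lem:start} we may take $l_0=3$, so the constants in \eqref{eq:evasion} and \eqref{eq:near-miss} are absolute. Put $\rho_*=\eta/(C_1n)$, where the absolute constant $C_1\ge8$ is so large that the event
\[
\mathcal G=\big\{\inf_t\delta(t)\ge\rho_*\big\}
\]
has probability at least $1-\eta/2$. Let $K$ and $\mu$ be given by Lemma~\ref{lem:area} with $\rho=\rho_*$. They are not random, and both $\ln K$ and $\ln(1/\rho_*)$ are at most $C\ln(n/\eta)$.

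Let $\mathcal R$ be the set of numbers $2^{-j}$, $j\ge1$, that are at least $\rho_*$. Define
\[
X=\sum_{\rho\in\mathcal R}\frac1{\rho^2}\int_0^{t_\infty}\one\{\delta(t)\le\rho\}\,\big(\nu_t\ln K+\mu_t\big)\big(\bD(0,\rho)\big)\,dt .
\]
By Lemmas~\ref{lem:evasion} and \ref{lem:area}, $\Ex X\le Cn\ln K\,\ln(1/\rho_*)$. Hence, with probability at least $1-\eta$, the event $\mathcal G$ occurs and
\begin{equation}\label{eq:X}
X\le C\eta^{-1}n\ln^2(n/\eta).
\end{equation}
We fix such a realization. Then $t_\infty=\infty$ by Lemma~\ref{lem:convergence}.

Let $t_k\le t\le t_{k+1}$ and $\delta_k=\delta(t_k)$. By Lemma~\ref{lem:tracks}(ii), $t-t_k\le2\kappa\delta_k$. Lemma~\ref{lem:track-properties}(i) then gives $|\delta(t)-\delta_k|\le6\kappa\delta_k$ and
\[
\{z:|F_{t_k}(z)|<\delta_k/2\}\subset\{z:|F_t(z)|\le\delta(t)\}.
\]
By Lemma~\ref{lem:start}, the vector $x^k$ satisfies the hypotheses of Lemma~\ref{lem:scales}. Therefore Lemma~\ref{lem:area} yields
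\[
\frac{\kappa}{t_{k+1}-t_k}=(1+\Omega(x^k))^2\le\frac{C}{\delta(t)^2}\Big(\ln K+\mu_t\big(\bD(0,\delta(t))\big)\Big).
\]
Let $N(\tau)$ be the number of indices $k$ with $t_k<\tau$. Integrating the last inequality over each of the corresponding steps, we get
\[
N(\tau)\le C\int_0^{\tau+1}\frac1{\delta(t)^2}\Big(\ln K+\mu_t\big(\bD(0,\delta(t))\big)\Big)\,dt .
\]
For each $t$ there is $\rho\in\mathcal R$ with $\rho/2<\delta(t)\le\rho$. If $\delta(t)\le1/4$, then $\nu_t(\bD(0,\rho))\ge1$. Otherwise $\delta(t)^{-2}\le16$. Consequently,
\begin{equation}\label{eq:N}
N(\tau)\le C\big((\tau+1)\ln K+X\big)\qquad\text{for all }\tau>0 .
\end{equation}

Given $\varepsilon$, put $r=\varepsilon/(2n)$. On $\partial Z_r$ we have $|z|\le2$, and so
$|g_0-f|\le2^n+R^n+3^n\le2R^n$. Thus \eqref{eq:time} holds for all $t\ge\tau$, where
\[
\tau=2n\ln(16n^2/\varepsilon)+3\le Cn\ln(n/\varepsilon).
\]
If $k\ge N(\tau)$, then $t_k\ge\tau$, and Lemma~\ref{lem:convergence} gives $\|x^k-\xi\|_\infty\le\varepsilon$. Now \eqref{eq:main} follows from \eqref{eq:X} and \eqref{eq:N}.
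\end{proof}

When the zeros are simple, the theorem provides an initial vector for the classical method. We denote by $\fsep$ the least distance between two zeros of $f$.

\begin{corollary}\label{cor:simple}
In Theorem~\ref{thm:main}, suppose that the zeros of $f$ are simple. Change to $h_k=1$ as soon as the computable condition $E(x^k)\le1/(4n)$ is met. With probability at least $1-\eta$, this happens after at most
\[
C\,n\ln\frac n\eta\,\Big(\ln\frac{8n}{\fsep}+\frac1\eta\ln\frac n\eta\Big)
\]
iterations. After $j$ further iterations, the distance to a root-vector in the maximum norm is at most $2^{1-2^j}$.
\end{corollary}

\begin{proof}
Let $\varepsilon=\fsep/(8n)$, and suppose that $\|x-\xi\|_\infty\le\varepsilon$. Then $d_i(x)\ge7n\varepsilon$, and
\[
|W_i(x)|=|x_i-\xi_i|\prod_{j\ne i}\Big|1+\frac{x_j-\xi_j}{x_i-x_j}\Big|\le\varepsilon e^{1/7}.
\]
Hence $E(x)\le1/(4n)$, and the first claim follows from Theorem~\ref{thm:main}.

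Now let $x$ be the first iterate with $E(x)\le1/(4n)$, and let $d=\max_id_i(x)$. By Proposition~\ref{prop:proinov}, each $x_i$ is within distance $d/(2n)$ of a zero of $f$. So $d\le2+d/n$, whence $d\le4$ and $|W_i(x)|\le1/2$. The second claim follows from the same proposition.
\end{proof}

\begin{example}\label{ex:lower}
We show that, for fixed $\eta$, the bound \eqref{eq:main} is optimal up to the factor $\ln n$. Let $f(z)=z^n$. If the components of $x$ form a regular polygon centered at $0$, then $W(x)=x/n$. Starting from \eqref{eq:start}, any iteration of the form \eqref{eq:relaxed} therefore gives
\[
x^k=x^0\prod_{j<k}(1-h_j/n).
\]
Suppose that $|h_j|\le1$ for all $j$, as is the case for the classical method and for both of our rules. Then $\|x^k\|_\infty\ge8n(1-1/n)^k$. Hence accuracy $\varepsilon$ requires
\[
k\ge(n-1)\ln(8n/\varepsilon).
\]
\end{example}

\begin{remark}
The proof of Theorem~\ref{thm:main}(ii) uses Lemma~\ref{lem:evasion} only for $\rho\ge\rho_*$. It therefore uses the randomness of only those terms of \eqref{eq:gamma} for which $2^{-l}r_l>\rho_*$. For a given $\eta$, the other terms may be deleted without affecting (ii). The series is then a finite sum, and $O(\eta^{-1}n^2\ln(n/\varepsilon))$ random numbers suffice to reach accuracy $\varepsilon$.
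\end{remark}

\begin{remark}
All our statements concern exact arithmetic, and we have not tried to optimize the constants. The iteration bound is proved for the randomized rule only; Theorem~\ref{thm:real} gives no such bound for the real rule. Algorithms of other kinds have lower total cost, see Pan \cite{Pan02}. Theorem~\ref{thm:main} shows that a worst-case bound nearly linear in the degree holds for the Weierstrass iteration itself, without deflation, auxiliary polynomials or corrector steps.
\end{remark}

\end{document}
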